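# The first Painlevé hierarchy is irreducible: strong minimality, algebraic independence and growth

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Define the Lenard polynomials by $L_0=1$, $L_{j+1}'=\mathcal KL_j$ and $L_{j+1}[0]=0$, where $\mathcal K=\frac14\partial^3-u\partial-\frac12u'$. Fix $m\ge1$, put $s_0=1$, and let $s_1,\dots,s_m\in\mathbb C$ be arbitrary. The $m$-th equation of the first Painlevé hierarchy is
$$\sum_{j=0}^m s_jL_{m+1-j}[u]=-\frac x2. \tag{1}$$
It has order $2m$. With $s_1=\dots=s_m=0$, the first two equations are
$$u''=3u^2+4x,\qquad u''''=10uu''+5u'^2-10u^3+16x .$$
We prove that every equation (1) defines new transcendents.

**Previous results.** For $m=1$, Nishioka [N1] and Umemura [U] proved irreducibility, and Nishioka [N2] proved that distinct solutions are algebraically independent. Their order of growth is $5/2$ (Shimomura [S3], Steinmetz [St]). Irreducibility and independence have since been studied extensively for the other second order Painlevé equations; see [NP] and, most recently, [EN]. These results rest on the analysis of invariant hypersurfaces, which suffices only in order two. In higher order, strong minimality is known for generic equations [DF], a class that excludes (1).

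For $m\ge2$ the best results I know are Shimomura's. The solutions are meromorphic [S1]. When $s_1=\dots=s_m=0$, they are transcendental and have order at least $(2m+3)/(m+1)$, and he conjectured equality [S2]. To my knowledge, the following theorems are new for every $m\geq 2$.

**Theorem 1.** *Let $K\supset\mathbb C(x)$ be a differential field, and let $u$ solve (1) in an extension of $K$. Then either $u$ is algebraic over $K$, or $u,u',\dots,u^{(2m-1)}$ are algebraically independent over $K$. No solution is algebraic over $\mathbb C(x)$.*

Thus (1) is strongly minimal, and hence irreducible in the sense of Nishioka and Umemura (see [NP]). No solution is exceptional. In particular, the theorem covers the pole-free solutions that describe critical behaviour of the KdV equation [Cl].

**Theorem 2.** *Fix one equation (1) for each $m$. Let $u_1,\dots,u_n$ be distinct elements of a differential field containing $\mathbb C(x)$, where $u_i$ solves the equation of order $2m_i$. Then the $u_i^{(j)}$, for $1\le i\le n$ and $0\le j<2m_i$, are algebraically independent over $\mathbb C(x)$.*

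**Theorem 3.** *The Nevanlinna characteristic of every solution of (1) satisfies $T(r,u)=O(r^{(2m+3)/(m+1)})$. In particular, Shimomura's conjecture holds.*

**Method.** The starting point is Chiba's idea [Ch]. The weights of the equation give a compactification in which Laurent series solutions correspond to fixed points, whose eigenvalues are the Kovalevskaya exponents. Adding the Laurent solutions to the phase space completes the flow.

We compute one sum of residues over these fixed points twice, before and after the completion. The comparison forces every invariant variety to reach an equilibrium at infinity (§3). There it can be classified (§4).

**Quoted results.** Besides standard complex geometry, we use the following.

* Every local solution of (1) extends meromorphically to $\mathbb C$. This is the Painlevé property of isomonodromic deformations [Mi, S1], the $s_j$ being further isomonodromic times; see also [Cl, §1]. The same holds for the stationary KdV equation $L_{m+1}[u]=\text{const}$ [SW, §6].
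* $\delta L_{j+1}/\delta u=-(j+\frac12)L_j$ [GD]. Hence, for constant $u$, we have $L_j=c_j(-u)^j$ with $c_j=4^{-j}\binom{2j}j$.
* If $f$ has degree $N\ge5$ and Galois group $S_N$ over a field of characteristic zero, then the Jacobian of $y^2=f$ is absolutely simple [Za].
* A derivation of a Noetherian domain containing $\mathbb Q$ preserves its normalization [Se].

"Very general" means outside a countable union of proper analytic subsets.

## 2. The completed phase space

### 2.1 Weights

Fix $n\ge1$. Let $\mathbb A=\mathbb C^{2mn+2}$ have coordinates $u_i^{(j)}$ ($0\le j<2m$), $z$ and $\eta$, of weights $j+2$, $2m+2$ and $1$. Put $\varepsilon=\eta^{2m+3}$. Let $X$ be the polynomial vector field of the following system, whose time we call $t$:
$$\sum_j s_j\eta^{2j}L_{m+1-j}[u_i]=-z/2\quad(1\le i\le n),\qquad z'=\varepsilon,\qquad \eta'=0 .$$
The field $X$ raises weights by one. At $\eta=1$ we get $n$ copies of (1), and all $\eta\neq0$ are equivalent by scaling. Let $E$ be the Euler field of the weights.

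For one factor $u=u_i$, put $U_k=\sum_{j\le k}s_j\eta^{2j}L_{k-j}$ and
$$U=\sum_{k=0}^mU_k\lambda^{m-k},\quad V=\tfrac12U',\quad W=(\lambda+u)U-V',\quad f=UW+V^2 .$$
The recursion gives
$$U'=2V,\quad V'=(\lambda+u)U-W,\quad W'=\varepsilon-2(\lambda+u)V,\quad f'=\varepsilon U. \tag{2}$$
Let $H_j$ be the coefficient of $\lambda^{m-j}$ in $f$, so that $H_j'=\varepsilon U_j$. At $\eta=0$,
$$f=\lambda^{2m+1}+z\lambda^m+H_1\lambda^{m-1}+\dots+H_m. \tag{3}$$
If $f\ne\lambda^{2m+1}$ has this form, then $(2m+1)f-\lambda\partial_\lambda f$ is nonzero and has degree at most $m$. Hence
$$\deg\gcd(f,\partial_\lambda f)\le m. \tag{4}$$

### 2.2 Adding the poles

Let $\mathcal M$ be the set of meromorphic integral curves $\gamma(t)$ of $X$. Evaluation at time $t$ identifies the curves regular at $t$ with $\mathbb A$. These charts make $\mathcal M$ a complex manifold. It is Hausdorff because any two curves share a chart.

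Identify $\mathbb A$ with the chart $t=0$. On $\mathcal M$ the field $X$ is complete, its flow being translation in $t$. The field $E$ generates the action $(c\cdot\gamma)(t)=c\cdot\gamma(ct)$ of $\mathbb C^*$.

Comparing the pole orders of the monomials of $L_{m+1}$ shows that all poles of $u=u_i$ are double. If $u\sim ct^{-2}$, the coefficient $l_j$ of $t^{-2j}$ in $L_j$ satisfies
$$(2j+2)l_{j+1}=(2j+1)\bigl(j(j+1)-c\bigr)l_j .$$
So $c=j(j+1)$ for some $1\le j\le m$. Residues vanish for $\eta\ne0$ because $H_1'=\varepsilon U_1$, and for $\eta=0$ by continuity. Thus, at each of its poles, $\sigma=u_1+\dots+u_n$ has the form $2w(t-t_0)^{-2}+O(1)$ with $w$ a positive integer.

**Lemma 1.** *There is an effective divisor $\Theta$ with support $\mathcal M\setminus\mathbb A$ such that $\sigma+2X^2\log\tau$ is holomorphic for every local equation $\tau$ of $\Theta$. Moreover $\Theta^a\cdot F>0$ for every compact irreducible analytic set $F\subset\mathcal M$ of dimension $a$.*

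*Proof.* Fix a curve and a circle about $t=0$ that avoids its poles. For nearby $\gamma$, put $P_\gamma(t)=\prod(t-t_0)^{w}$, the product being over the poles inside the circle. The power sums of the roots are constant multiples of $\oint t^{j+1}\sigma\,dt$, so $P_\gamma$ is holomorphic in $\gamma$. Take $\tau=P_\gamma(0)$.

Translates of $\Theta$ under the flow have the same Chern class, and some translate does not contain $F$. If $a>0$, this translate meets $F$, because its complement is an affine space. Now induct on $a$. ∎

The construction also shows that the number of poles in $|t|\le1$ is locally bounded on $\mathcal M$.

### 2.3 The truncated system

Let $\mathcal N=\{\eta=0\}\subset\mathcal M$. The polynomials $f_1,\dots,f_n$ are constant along each $\gamma\in\mathcal N$. Their coefficients define a holomorphic equivariant map
$$h:\mathcal N\to B=\mathbb C^{1+mn}.$$

Let $C_i$ be the smooth compact model of $y^2=f_i$. Near its point $\infty$, choose $k=\sqrt\lambda$ with $y\sim k^{2m+1}$. The functionals $\omega\mapsto\operatorname{Res}_\infty k\omega$ define a vector $v\in\operatorname{Lie}\prod_i\operatorname{Jac}C_i$. Let $A$ be the smallest abelian subvariety tangent to $v$.

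On each $C_i$ put
$$\chi=(V+y)/U,\qquad \psi(t,P)=\exp\int_{t_0}^t\chi(t,P)\,dt ,$$
with $t_0$ general. Then $\chi'=\lambda+u-\chi^2$ and $\chi=k+O(1/k)$. The next lemma comes from Krichever's construction [Kr].

**Lemma 2.** *Let $\gamma\in\mathcal N$, and let $\mathbb C(\gamma)$ be the field generated by its coordinates.*

1. *$\operatorname{trdeg}_{\mathbb C}\mathbb C(\gamma)\ge\dim A$.*
2. *Suppose that equality holds and that $A$ maps onto $\operatorname{Jac}C_i$. Suppose that $\psi(\cdot,P)$ is algebraic over $\mathbb C(\gamma)$ for some $P\in C_i$ at which $\lambda$ is unramified. Then $C_i$ has positive genus and $P-\infty$ is torsion.*
3. *If $f_i$ is $\lambda-c$ times a square, then $u_i+c$ and all its derivatives tend to $0$ along a general ray.*

*Proof.* (1) The vector $(1,\chi)$ spans the eigenline bundle $\mathcal L(t)$ of $\begin{pmatrix}-V&U\\W&V\end{pmatrix}$ on $C_i$. By (2), the fundamental matrix of $\psi''=(\lambda+u)\psi$ identifies $\mathcal L(t_0)$ with $\mathcal L(t)$ away from $\infty$. In the frames $(1,\chi)/k$ at $\infty$, this identification is multiplication by $e^{k(t-t_0)}(1+O(1/k))$. So the classes of these bundles move linearly with velocity $\pm v$. They also depend rationally on $\gamma(t)$, which proves (1).

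(2) Rigidify $\mathcal L(t)$ by the above frame at $\infty$ and by $\psi\cdot(1,\chi)$ at $P$. This lifts the linear motion to the generalized Jacobian $\mathcal G$ of modulus $P+\infty$, times the other Jacobians. The lift depends rationally on $\gamma(t)$ and $\psi(t,P)$. The Zariski closure of the lifted one-parameter subgroup therefore has dimension at most $\dim A$. It maps onto $A$, so it is an abelian variety.

In positive genus, the extension $\mathcal G$ of $\operatorname{Jac}C_i$ by $\mathbb C^*$ therefore splits up to isogeny. So its class $P-\infty$ is torsion. In genus zero, write $\lambda=\nu^2+c$. Then $\mathcal G=\mathbb C^*$, and the subgroup is $e^{\pm\nu(P)t}$. This is nontrivial, so it cannot lie in the image of an abelian variety.

(3) The function $\psi e^{-\nu(t-t_0)}$ is rational in $\nu$, equals $1$ at infinity, and has poles bounded by a divisor independent of $t$. Clearing the denominator gives a monic differential operator $Q$ with $(\partial^2-u)Q=Q(\partial^2+c)$. The kernel of $Q$ is stable under $\partial^2$, so its Wronskian $\Delta$ is an exponential polynomial. Comparing coefficients gives $u+c=-2(\log\Delta)''$. On a general ray one exponential dominates $\Delta$, and the claim follows. ∎

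**Lemma 3.** *The map $h$ is proper.*

*Proof.* It suffices to treat $n=1$. We use a rescaling of Zalcman type. Let $\|\cdot\|$ be a weighted norm on $\mathbb A$, equal to $\infty$ at poles. Take a sequence of curves with $h$ bounded, and put $\mu=\min_{|t|\le1}\|\gamma(t)\|$ for each. If $\mu$ is bounded along a subsequence, continuity of the flow gives a convergent subsequence.

Suppose $\mu\to\infty$. Start at a regular point $t_1$ with $|t_1|<1/4$. Whenever some point within distance $\mu/(4\|\gamma(t_j)\|)$ of $t_j$ has less than half the norm, move to it. These radii sum to at most $1/2$, so the process stays in the unit disc and stops.

Recentre at the last point and rescale its norm to $1$. A subsequence converges to a curve with $f=\lambda^{2m+1}$ and norm at least $1/2$ everywhere. This contradicts Lemma 2(3). ∎

**Lemma 4.** *There is a smooth extension $\tilde h:\mathcal M\to B$ of $h$, with first coordinate $z$, having the following property. For each closed ball $K\subset B$, there are a relatively compact open set $\Omega\supset h^{-1}(K)$ in $\mathcal M$ and constants $\eta_0,C>0$ such that:*

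1. *$\tilde h(\partial\Omega\cap\{|\eta|\le\eta_0\})$ misses $K$;*
2. *on $\Omega$, the derivative of $\tilde h$ along the flow is at most $C|\varepsilon|$.*

*Proof.* Glue the functions $H_j(\gamma(t))$ from the different charts by a partition of unity. Since $H_j'=\varepsilon U_j$, their derivatives along the flow and their mutual differences are $O(\varepsilon)$, locally uniformly. This gives (2). By Lemma 3, $h^{-1}(K)$ has a relatively compact neighbourhood $\Omega$, and (1) follows by compactness. ∎

Consequently, suppose an orbit with small $\eta\neq0$ starts in $\Omega$ with $\tilde h$ near the centre of $K$. Then for small $\delta$ it stays in $\Omega$ for $|t|\le\delta/|\varepsilon|$, and $\tilde h$ changes by at most $C\delta$.

**Proof of Theorem 3.** Take $n=1$. Let $\gamma$ be the curve of $u$, based at a regular point $x_0$. As $c\to0^+$, the curve $c\cdot\gamma$ tends to the origin, and it has $\varepsilon=c^{2m+3}$. So its translates by $|t|\le\delta c^{-2m-3}$ stay in a fixed compact set. It therefore has $O(c^{-4m-6})$ poles in that disc.

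The disc corresponds to $|x-x_0|\le r=\delta c^{-2m-2}$. Hence $N(r,u)=O(r^{(2m+3)/(m+1)})$. Equation (1) expresses $u^{m+1}$ as a differential polynomial of degree at most $m$. Clunie's lemma then gives $m(r,u)=O(\log(rT(r,u)))$ outside a set of finite measure. Monotonicity of $T$ finishes the proof. ∎

## 3. Invariant varieties reach an equilibrium

Call $\Sigma\subset\mathbb A$ *admissible* if it is an irreducible closed algebraic set, invariant under $X$ and $E$, and not contained in $\{\eta=0\}$. Write $\dim\Sigma=d+2$. If solutions $u_1,\dots,u_n$ generate a differential field of transcendence degree $d$ over $\mathbb C(x)$, then the cone over their locus in $\{\eta=1\}$ is admissible of dimension $d+2$.

Fix such a $\Sigma$. Each component $Z$ of $\Sigma\cap\{\eta=0\}$ is an invariant cone of dimension $d+1$. By invariance, the closures $\bar\Sigma$ and $\bar Z$ in $\mathcal M$ are analytic. Choose $Z$ so that the cone $B_Z=h(\bar Z)$ has the largest possible dimension, say $b+1$. The general fibre of $\bar Z\to B_Z$ has dimension $a=d-b$.

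The next lemma is a form of the relation between tau functions and the classical action; compare [ILP].

**Lemma 5.** *For $c\ne0$, the bundle $\mathcal O(\Theta)$ has a holomorphic connection on $\mathcal M\cap\{\eta=c\}$.*

*Proof.* We may take $c=1$. Equation (1) is the Euler–Lagrange equation of
$$\ell=\sum_j\frac{s_jL_{m+2-j}}{m+\frac32-j}-\frac{xu}2 .$$
Its Poincaré–Cartan form $\vartheta_0$ is polynomial and satisfies $i_Xd\vartheta_0=0$ and $\vartheta_0(X)=\ell$.

Write $\equiv$ for congruence modulo $X^2$ of polynomials. From $H_j'=U_j$ and (1) we get $L_j'\equiv0$ for $j\le m+1$. Also $u=G'$ for a polynomial $G$, so $2u+xu'=(xG)''\equiv0$. Applying $\mathcal K$ to (1) gives $L_{m+2}'\equiv(2u+xu')/4\equiv0$. Therefore $\ell'\equiv u/2$.

Add a suitable exact form to $-\vartheta_0$ and sum over the factors. We obtain a polynomial form $\vartheta$ with
$$i_Xd\vartheta=0,\qquad X(\vartheta(X))=-\sigma/2 .$$

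Work in a flow box of $X$. No orbit lies in $\Theta$, so invariant functions and forms that are holomorphic off $\Theta$ extend across it. By Lemma 1, the function $\vartheta(X)-X\log\tau$ has a holomorphic $X$-derivative, and so it is holomorphic. Multiplying $\tau$ by a unit, we make it zero. Then $\vartheta-d\log\tau$ is invariant, hence holomorphic. These local forms define the connection. ∎

**Proposition 6.** $a\le b$.

*Proof.* First we show that no component of $h(\bar\Sigma\cap\mathcal N)$ lies in $\{z=0\}$. Let $p\in\bar\Sigma\cap\mathcal N$ have $z=0$. Approximate it by points of $\bar\Sigma$ with $\eta\ne0$, and flow them for time $\delta/\varepsilon$. By Lemma 4 we get a limit $p'\in\bar\Sigma\cap\mathcal N$ with $z=\delta$ and $|h(p')-h(p)|\le C\delta$. This proves the claim.

Let $\Sigma_c$ be the $d$-dimensional cycle $\bar\Sigma\cap\{z=1,\eta=c\}$. Then $h(\Sigma_0)$ has dimension $b$. Choose a small ball $K$ about a general point of a $b$-dimensional component. Choose a linear projection $\varpi:B\to\mathbb C^b$ that gives coordinates on $h(\Sigma_0)\cap K$. Let $\beta\ge0$ be a bump form of top degree on $\mathbb C^b$, concentrated near the image of the centre.

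By Lemma 4(1), for small $c$ the closed form $\tilde\beta=(\varpi\tilde h)^*\beta$ has compact support in $\Sigma_c\cap\Omega\cap\tilde h^{-1}(\operatorname{int}K)$. Extend it by zero. For a smooth Chern form $c_1(\Theta)$, put
$$I(c)=\int_{\Sigma_c}c_1(\Theta)^a\wedge\tilde\beta .$$
Integration over equidimensional fibres is continuous, so $I$ is continuous. Lemma 1 gives $I(0)>0$.

For $c\ne0$, Lemma 5 and Stokes' theorem let us replace $c_1(\Theta)$ by a holomorphic 2-form. Its $a$-th power vanishes on $\Sigma_c$ if $2a>d$. Hence $2a\le d=a+b$. ∎

**Proposition 7.** *The field $X$ vanishes at some nonzero point of $Z$.*

*Proof.* The field $Y=E+X$ generates the $\mathbb C^*$-action on $\mathcal M$ that rescales curves about $t=-1$. Its zeros $p$ are the finitely many curves with
$$z=\eta=0,\qquad u_i=2w_i(t+1)^{-2}.$$
They all lie in $\mathbb A$. Being isolated fixed points of a holomorphic $\mathbb C^*$-action, they are nondegenerate. These are Chiba's fixed points: the eigenvalues are the Kovalevskaya exponents and the weights of $z$ and $\eta$. Put $w(p)=\sum w_i=\sigma(p)/2$.

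We use Bott's method [Bo]. Put $D=\bar\partial-i_Y$ and $N=\dim Z=a+b+1$. Let $\pi$ be a smooth $(1,0)$-form off the zeros, with $\pi(Y)=1$, equal to $\langle\cdot,Y\rangle/|Y|^2$ near each zero. Then $\Phi=-\pi\wedge\sum_j(\bar\partial\pi)^j$ satisfies $D\Phi=1$.

Let $\varphi=\sum\varphi_{j,j}$ be $D$-closed. Then $\varphi=D(\Phi\wedge\varphi)$ off the zeros. Since $Y$ is tangent to $\bar Z$, Stokes' theorem gives, for a relatively compact domain $G$ containing the zeros,
$$\int_{\bar Z\cap G}\varphi=\int_{\bar Z\cap\partial G}\Phi\wedge\varphi+\sum_{p\in Z}\varphi_{0,0}(p)\,r_p. \tag{5}$$
Here $-r_p$ is the integral of $\Phi$ over the intersection of $Z$ with a small sphere about $p$. Indeed, at radius $\delta$ we have $\pi=O(\delta^{-1})$ and $\bar\partial\pi=O(\delta^{-2})$, and the intersection has volume $O(\delta^{2N-1})$ along a sequence $\delta\to0$. So only $\varphi_{0,0}(p)$ contributes in the limit.

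*First evaluation, in $\mathbb A$.* Suppose that $X$ has no zero on $Z\setminus\{0\}$. Near this set, choose a $(1,0)$-form $\pi_0$ with $\pi_0(X)=1$, of weight $-1$ under positive scalings. Far from the origin take $\pi=\pi_0/\pi_0(Y)$.

Apply (5) to the function $\varphi=(\sigma/2)^a$ on a weighted ball of radius $r$. The left side is zero. By scaling, the boundary term is $O(r^{2a-N})$, which tends to zero by Proposition 6. Thus
$$\sum_p w(p)^ar_p=0. \tag{6}$$

*Second evaluation, in $\mathcal N$.* Let $\Theta'$ be the translate of $\Theta$ consisting of the curves with a pole at $t=-1$. It is $Y$-invariant. Near $p$, its equation $P_\gamma(-1)$ has weight $-w(p)$ for $Y$.

Choose a metric on $\mathcal O(\Theta')$, and let $g$ be the squared norm of the canonical section. Then $\kappa=\bar\partial\partial\log g$ and $\mu=-Y\log g$ extend smoothly across $\Theta'$. They satisfy $D(\kappa+\mu)=0$ and $\mu(p)=w(p)$.

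On $B$, let $\varrho$ be a weighted homogeneous sum of even powers of the moduli of the coordinates. Construct $\Phi_E$ as above for the field $E$, using a constant multiple of $\partial\log\varrho$. Take a cutoff function $\phi$ equal to $1$ near $0$, and put $\Psi=\phi+\bar\partial\phi\wedge\Phi_E$. This form is $(\bar\partial-i_E)$-closed and has compact support. Its integral over $B_Z$ is a nonzero multiple of the generalized Lelong number of $B_Z$ for the weight $\log\varrho$, so it is nonzero.

Since $h$ is proper and $h_*Y=E$, the form $\varphi=(\kappa+\mu)^a\wedge h^*\Psi$ is $D$-closed with compact support. Its top-degree part on $\bar Z$ is $\kappa^a\wedge h^*\Psi_{b+1,b+1}$. By (5) and Lemma 1,
$$\sum_p w(p)^ar_p=\int_{\text{fibre}}\kappa^a\cdot\int_{B_Z}\Psi\ne0 .$$
This contradicts (6). ∎

## 4. Structure at the equilibrium

Let $e\in Z$ be the point given by Proposition 7. After scaling, it has $u_i=-\zeta_i$ with $\zeta_i^{m+1}=1$, and all derivatives are zero. In the $i$-th factor,
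$$U=\zeta_i^mR(\lambda/\zeta_i),\qquad f_i=(\lambda-\zeta_i)U^2,\qquad\text{where } R(\lambda)=\sum_{j=0}^mc_j\lambda^{m-j}.$$
Let $\rho_1,\dots,\rho_m$ be the roots of $R$. By (4), they are simple and different from $1$.

Index the nodes of the curves $y^2=f_i$ by $\iota=(i,j)$. The node $\iota$ lies at $\lambda_\iota=\zeta_i\rho_j$. Choose $\nu_\iota\neq0$ with $\nu_\iota^2=\zeta_i(\rho_j-1)$.

**Lemma 8.** *We have $0<|\rho_j|<1$. For distinct nodes $\iota,\iota'$ of the same factor, $\nu_\iota/\nu_{\iota'}$ is neither purely imaginary nor rational.*

*Proof.* The $c_j$ are positive and strictly decreasing, so the Eneström–Kakeya theorem gives the first claim. We may take $\zeta_i=1$. Then $\operatorname{Re}\nu_\iota^2<0$ for every node, which excludes imaginary ratios.

The polynomial $4^mR(\lambda/4)$ is monic with integer coefficients. So each $2\nu_\iota$ is a nonzero algebraic integer, and all its conjugates have modulus less than $2\sqrt2$.

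Suppose the ratio is rational. It is not $\pm1$, so we may write $\nu_\iota/\nu_{\iota'}=\pm p/q$ with coprime $p>q\ge1$. By Bézout's identity, $2\nu_\iota/p$ is an algebraic integer. Taking norms gives $p<2\sqrt2$, so $p=2$. Then $1+\nu_\iota^2$ is a nonzero algebraic integer with all its conjugates in the open unit disc. This is impossible. ∎

### 4.1 Monodromy

Work in the slice $z=z(e)$ of $B$, near $h(e)$. Let $\alpha_\iota$ be the squared difference of the two roots of $f_i$ near $\lambda_\iota$. Its differential at $h(e)$ is a nonzero multiple of $\delta f_i\mapsto\delta f_i(\lambda_\iota)$. So the $\alpha_\iota$ are local coordinates on the slice.

Let $Z_e$ be any analytic branch of $Z$ at $e$. It dominates a branch of $B_Z$, whose slice is an irreducible germ $S$ of dimension $b$. Let $J$ be the set of nodes with $\alpha_\iota\not\equiv0$ on $S$. Let $J_i$ be the part of $J$ in the $i$-th factor.

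Let $S^\circ$ be the smooth part of $S$ on which $\alpha_\iota\neq0$ for all $\iota\in J$. Over $S^\circ$, the curve $C_i$ has genus $|J_i|$.

**Proposition 9.** *At a very general point of $S$, we have $\dim A=a=b$, and $A$ maps onto each $\operatorname{Jac}C_i$. Each projection of germs $S\to\mathbb C^{J_i}$ is surjective.*

*Proof.* A loop in $S^\circ$ has a winding vector $\mathbf n\in\mathbb Z^J$, formed by the winding numbers of the $\alpha_\iota$. An analytic arc through the origin gives such a vector $\mathbf n^0$ with positive entries.

A Laurent monomial in the $\alpha_\iota$ with zero winding on every loop has roots of all orders. It is therefore a unit on the normalization of $S$, and is bounded above and below near the origin.

*The winding vectors span a space of dimension at least $b$.* Choose a chain $S=S_0\supset\dots\supset S_b=\{0\}$, where $S_j$ is a component of $S_{j-1}\cap\{\alpha_{\iota_j}=0\}$ and $\alpha_{\iota_j}\not\equiv0$ on $S_{j-1}$. Consider a nontrivial monomial in the $\alpha_{\iota_j}$, and let $j$ be the first index occurring in it. Near a general point of $S_j$, the monomial tends to $0$ or $\infty$. So it has nonzero winding on some loop, which proves the claim.

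Now consider the rational first homology of $\prod\operatorname{Jac}C_i$. For a given subspace, being the homology of an abelian subvariety tangent to $v$ is a closed analytic condition on the universal cover of $S^\circ$. There are countably many subspaces. So at a very general point, each such condition that holds does so identically. Hence $H_A=H_1(A,\mathbb Q)$ is invariant under monodromy.

The vanishing cycles $\delta_\iota$, $\iota\in J$, form a basis of a Lagrangian subspace $\Lambda=\mathbb Q^J$. Put $T=H_A\cap\Lambda$. Let $T'\subset\mathbb Q^J$ be the image of $H_A$ under intersection with the $\delta_\iota$. Since $H_A$ is symplectic and $T$ is isotropic,
$$\dim T+\dim T'=2\dim A,\qquad \dim T\le\dim A .$$
The Picard–Lefschetz formula gives $\mathbf n\,T'\subset T$, where the product is componentwise. Taking $\mathbf n=\mathbf n^0$ shows that $\dim T=\dim A$ and $\mathbf n^0T'=T$. Hence every $\mathbf n/\mathbf n^0$ preserves $T$.

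The diagonal matrices preserving $T$ form a subalgebra of $\mathbb Q^J$. It consists of the vectors constant on the blocks of some partition of $J$. There are at least $b$ blocks, and $T$ is a direct sum over the blocks.

Use the differentials $\omega_\iota$ dual to the $\delta_\iota$ as coordinates on the Lie algebra. Then $\operatorname{Lie}A=T\otimes\mathbb C$. As we approach $h(e)$,
$$\omega_\iota\longrightarrow\frac1{2\pi \sqrt{-1}}\,d\log\frac{\nu-\nu_\iota}{\nu+\nu_\iota},\qquad \nu^2=\lambda-\zeta_i . \tag{7}$$
So $v$ tends to a nonzero multiple of $(\nu_\iota)_{\iota\in J}$, and this vector lies in $T\otimes\mathbb C$. All its entries are nonzero, so every block contributes to $T$. With Proposition 6 and Lemma 2(1), we get
$$a\le b\le\#\{\text{blocks}\}\le\dim A\le a .$$

Thus each block contributes exactly one rational line. The $\nu_\iota$ within a block therefore have rational ratios. By Lemma 8, a block contains at most one node of each factor. Hence $T\to\mathbb Q^{J_i}$ and $A\to\operatorname{Jac}C_i$ are onto.

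Finally, if $\iota$ and $\iota'$ lie in one block, then $\alpha_\iota^{n^0_{\iota'}}/\alpha_{\iota'}^{n^0_\iota}$ has zero winding. So $\alpha_\iota$ and $\alpha_{\iota'}$ have the same zeros on $S$. Choosing one coordinate from each block therefore gives a finite, hence surjective, map of germs $S\to\mathbb C^b$. We can make the choice include $J_i$. ∎

**Lemma 10.** *Let $\iota\notin J$. Let $\gamma$ be very general in $Z_e$, and let $P\in C_i$ lie over the node $\iota$. Then $\psi(\cdot,P)$ is transcendental over $\mathbb C(\gamma)$.*

*Proof.* Suppose not. Proposition 9 and Lemma 2(2) show that $J_i\neq\emptyset$ and that $P-P^*$ is torsion, where $P^*$ is the hyperelliptic conjugate of $P$. So, for some integer $N\ge1$,
$$N\int_{P^*}^P(\omega_{\iota'})_{\iota'\in J_i}=\mathbf p+\Pi\mathbf q,$$
where $\Pi$ is the period matrix and $\mathbf p,\mathbf q$ are integer vectors. Since the point is very general, this relation holds identically on the universal cover of $S^\circ$.

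Approach $h(e)$ along an arc. The integrals stay bounded, while the least eigenvalue of $\operatorname{Im}\Pi$ tends to infinity. So $\mathbf q=0$, and the integrals are real. By (7), $|\nu_\iota-\nu_{\iota'}|=|\nu_\iota+\nu_{\iota'}|$. Then $\nu_\iota/\nu_{\iota'}$ is purely imaginary, contrary to Lemma 8. ∎

### 4.2 Formal invariant hypersurfaces

Let $(\hat{\mathcal O},\mathfrak m)$ be the completed local ring of $\mathbb A$ at $e$. The following is a WKB expansion at a double turning point.

**Lemma 11.** *For each node $\iota=(i,j)$ and each sign, there are unique $\xi=\xi_\iota^\pm\in\mathfrak m$ and $\hat\chi\in\hat{\mathcal O}[[\lambda-\lambda_\iota]]$ such that $\hat\chi\equiv\pm\sqrt{\lambda-\zeta_i}$ modulo $\mathfrak m$ and*
$$W+2V\hat\chi-U\hat\chi^2-\varepsilon\partial_\lambda\hat\chi=\xi. \tag{8}$$
*They have the following properties.*

1. *$X\xi=q\xi$, with $q(e)=\mp2\nu_\iota$.*
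2. *For fixed $i$, the $\xi_\iota^\pm$ together with $z$ and $\eta$ are formal coordinates on the $i$-th factor.*
3. *Modulo any power of $\eta$, the series $\xi$ agrees with an algebraic power series.*

*Proof.* Put $\mathcal D=2V-2U\hat\chi-\varepsilon\partial_\lambda$. Modulo $\mathfrak m$, this operator is multiplication by a series with a simple zero at $\lambda_\iota$. So $(\phi,q)\mapsto\mathcal D\phi-q$ is a bijection
$$\hat{\mathcal O}[[\lambda-\lambda_\iota]]\oplus\hat{\mathcal O}\to\hat{\mathcal O}[[\lambda-\lambda_\iota]].$$
Successive approximation gives existence and uniqueness, over $\hat{\mathcal O}$ and over any of its quotients.

(1) Applying $X$ to (8) and using (2) gives
$$\mathcal D\bigl(X\hat\chi+\hat\chi^2-\lambda-u\bigr)-X\xi=2\hat\chi\xi .$$
Hence $X\xi=q\xi$, where $q$ is determined by
$$\mathcal D\phi-q=2\hat\chi. \tag{9}$$
Evaluating at $e$ and $\lambda=\lambda_\iota$ gives $q(e)$.

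(2) The variable $u^{(2m-1)}$ occurs linearly in $V$, with a nonzero constant coefficient. It does not occur in $U$ or $W$. So $d\xi(e)\ne0$. These $2m$ differentials are eigenvectors of the linear part of $X$, with distinct nonzero eigenvalues. The differentials $dz$ and $d\eta$ have eigenvalue zero. So all of them are independent.

(3) Expand in the parameter $\varepsilon$ that appears explicitly in (8). At order zero, $(U\hat\chi_0-V)^2=f-\xi_0U$. The series $U\hat\chi_0-V$ has a simple zero $\lambda_*\in\lambda_\iota+\mathfrak m$. So the discriminant of $f-\xi_0U$ vanishes. This is a nontrivial polynomial equation for $\xi_0$, as one sees at $e$.

Thus $\xi_0$, $\hat\chi_0$ and $\lambda_*$ are algebraic. Each higher term is obtained from earlier ones by ring operations, differentiation, evaluation at $\lambda_*$ and division by $V-U\hat\chi_0$. ∎

**Proposition 12.** *Let $\hat\Sigma$ be a formal branch of $\Sigma$ at $e$ that contains $Z_e$. Then $\xi_\iota^\pm=0$ on $\hat\Sigma$ for every $\iota\notin J$.*

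*Proof.* On $Z_e$, the polynomial $f_i$ has a double root $\lambda_*$ near $\lambda_\iota$, constant along orbits. If $U(\lambda_*)\not\equiv0$, then $\chi(P)=V/U=U'/2U$ at $\lambda_*$. So $\psi(\cdot,P)^2$ is a multiple of $U(\lambda_*)$, contrary to Lemma 10.

Hence $U(\lambda_*)=0$, and (2) gives $V(\lambda_*)=W(\lambda_*)=0$. On $Z_e$, the functions $(V\pm y)/U$ are therefore regular near $\lambda_\iota$, and they solve (8) with $\xi=0$. By uniqueness they are the restrictions of $\hat\chi$. Evaluating (9) at $\lambda_*$ gives $q=-2\chi(P)$ on $Z_e$, for one of the two points $P$ over the node.

Suppose that $\xi\ne0$ on $\hat\Sigma$. Normalize the ring of $\hat\Sigma$, and localize at a prime above the divisor $Z_e$. This gives a discrete valuation ring that is stable under $X$. Its maximal ideal is also stable, being minimal over the constant $\eta$. Choose integers $k>0$ and $l$ so that $g=\xi^k/\eta^l$ is a unit. Its residue $\bar g\neq0$ satisfies
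$$X\bar g=-2k\,\chi(P)\,\bar g. \tag{10}$$

By Lemma 11(3), $\bar g$ is also the residue of an element of a finite extension of $\mathbb C(\Sigma)$. The valuation is nontrivial on that extension, so its residue field there has transcendence degree at most $d+1$ over $\mathbb C$. That residue field contains $\mathbb C(Z)$. So $\bar g$ is algebraic over $\mathbb C(Z)$.

Along a very general orbit, (10) makes $\psi(\cdot,P)^{-2k}$ a constant multiple of $\bar g$. This contradicts Lemma 10. ∎

## 5. Proof of Theorem 1

**Step 1. For $n=1$, the only admissible set is $\mathbb A$.**

Take $\Sigma$ admissible of least dimension. Its singular locus is invariant, so it lies in $\{\eta=0\}$. By Proposition 9, $S$ is the coordinate subspace $\mathbb C^J$, with $|J|=b$ and $d=2b$. We must exclude $b<m$.

If $b=0$, then (1) has an algebraic solution. Being meromorphic, it is rational. But at infinity, $u^{m+1}$ dominates (1) if $\deg u\ge1$, and $x$ dominates otherwise. So this case is impossible.

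Suppose that $0<b<m$. Let $\mathcal Y$ be the scheme of pairs $(R_0,f_0)$ of monic polynomials, of degrees $m-b$ and $2b+1$, such that $f=R_0^2f_0$ has the form (3). It is a weighted cone cut out by $m$ equations in $\mathbb C^{m+b+1}$.

The image of the differential of $(R_0,f_0)\mapsto f$ consists of all multiples of $R_0\gcd(R_0,f_0)$ of degree at most $2m$. This polynomial divides $f$ and $\partial_\lambda f$. By (4), it has degree at most $m$ away from the vertex, so the $m$ equations have independent differentials there.

Thus $\mathcal Y$ is a complete intersection of dimension $b+1\ge2$, smooth away from its vertex. It is normal and connected, hence irreducible. Its image in $B$ contains $S$, so the image equals $B_Z$. Consequently, every coordinate subspace $\mathbb C^{J'}$ with $|J'|=b$ is the slice of a branch of $B_Z$ at $h(e)$.

Each of these branches is dominated by a branch of $Z$ at $e$. To see this, lift a sequence of general points of $\mathbb C^{J'}$ tending to $h(e)$ to $\bar Z$. By Lemma 3, a subsequence converges. By Lemma 2(3), translates of the limit tend to $e$. So suitable translates of a subsequence of the lifts tend to $e$, and infinitely many of them lie on one branch of $Z$.

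Proposition 12 and a comparison of dimensions now show that $\Sigma$ contains the smooth formal variety
$$\{\xi_\iota^\pm=0:\iota\notin J'\}$$
for every $J'$ of size $b$. Since $b\geq1$, the tangent spaces of these varieties span the whole tangent space along $\Gamma=\{\text{all }\xi_\iota^\pm=0\}$. As $\Sigma\ne\mathbb A$, it follows that $\Gamma$ lies in the singular locus of $\Sigma$. But $\eta$ does not vanish identically on $\Gamma$, a contradiction.

In particular, every solution has transcendence degree $2m$ over $\mathbb C(x)$.

**Step 2. For every $n$ and every admissible $\Sigma$, the number $d$ is a multiple of $2m$.**

By Step 1, $\Sigma$ dominates each factor. So the differentials of the coordinates of one factor are generically independent on $\Sigma$, and hence on each formal branch. By Lemma 11(2), no $\xi_\iota^\pm$ vanishes on $\hat\Sigma$. By Proposition 12, $J$ contains every node.

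Proposition 9 now shows that, at a very general point of $S$, each $f_i$ is a very general polynomial (3) with $z=z(e)$. The corresponding Jacobian is simple. This is trivial for $m=1$. For $m\ge2$, the generic polynomial (3) specializes to $\lambda^{2m+1}+H_{m-1}\lambda+H_m$, so it has Galois group $S_{2m+1}$. Thus [Za] applies, and scaling allows us to fix $z\ne0$.

So $A$ is an abelian subvariety of a product of simple abelian varieties of dimension $m$. Hence $d=2\dim A$ is a multiple of $2m$.

**Step 3. Arbitrary $K$.**

This is the usual argument with a Morley sequence. Suppose that $u$ generates a differential field of transcendence degree $\delta>0$ over $K$. We may assume that $K$ is algebraically closed. Take $K$-isomorphic copies $u_1,\dots,u_n$ of $u$ that are independent over $K$.

The locus of $(u,\dots,u^{(2m-1)})$ is defined over a subfield of $K$ of some finite transcendence degree $c$ over $\mathbb C(x)$. So the copies and their derivatives have transcendence degree at most $n\delta+c$ over $\mathbb C(x)$. Each copy raises this degree, and by Step 2 it raises it by $2m$. Hence $2mn\le n\delta+c$ for all $n$, so $\delta=2m$. ∎

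## 6. Proof of Theorem 2

We specialize to Puiseux series, a device used by Eagles and Nagloo [EN] for the second Painlevé equation. Let $\mathcal P$ be the algebraically closed differential field of formal Puiseux series at $x=\infty$.

Comparing orders in (1) shows that a solution in $\mathcal P$ has leading term $-\theta x^{1/(m+1)}$, where $2c_{m+1}\theta^{m+1}=-1$. On Puiseux series, the dominant part of the linearization is multiplication by a nonzero multiple of $x^{m/(m+1)}$. So each of the $m+1$ values of $\theta$ gives exactly one solution $\hat u_\theta$.

By Lemma 11, the linearized truncated equation at $u=-1$ has characteristic roots $\pm2\sqrt{\rho_j-1}$. The Newton polygon at infinity therefore shows that the formal exponential solutions of the linearized equation at $\hat u_\theta$ have logarithmic derivatives with leading terms
$$\pm2\bigl((\rho_j-1)\,\theta\,x^{1/(m+1)}\bigr)^{1/2}.$$
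These terms are invariants of the differential module over $\mathcal P$. The sum of their squares determines $\theta$, because $\sum(\rho_j-1)\ne0$. Thus:

(∗) *The linearized equations at distinct solutions in $\mathcal P$ are not isomorphic over $\mathcal P$.*

Take a minimal counterexample $u_1,\dots,u_n$ to Theorem 2. By Theorem 1, $n\ge2$, and each $u_i$ is algebraic over the differential field generated by the others. Comparing transcendence degrees shows that all the $m_i$ are equal.

Let $F$ be the algebraic closure of $\mathbb C(x)\langle u_1,\dots,u_n\rangle$. In the differential module $\Omega_{F/\mathbb C(x)}$, let $\Omega_i$ be the submodule spanned by the $du_i^{(j)}$. It is the module of the linearized equation at $u_i$. Any $n-1$ of the $\Omega_i$ give a direct sum decomposition. Taking the quotient by $\Omega_3+\dots+\Omega_n$ shows that $\Omega_1\cong\Omega_2$ over $F$.

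*The case $n=2$.* By Theorem 1, the assignment $u_1\mapsto\hat u_\theta$ extends to a differential embedding $F\to\mathcal P$. It sends $u_2$ to a different solution, contradicting (∗). So any two distinct solutions are independent.

*The case $n\ge3$.* Let $F_0$ be the algebraic closure of $\mathbb C(x)\langle u_1,u_2\rangle$. The matrix $G$ of the isomorphism $\Omega_1\cong\Omega_2$ satisfies a linear differential system over $F_0$. Adjoin a fundamental matrix of this system to obtain a differential field $F_1\supset F_0$, independent from $F$ over $F_0$. The entries of $G$ are $F_1$-linear combinations of constants of $FF_1$.

Let $c$ be such a constant. By Theorem 1, the transcendence degrees of $FF_1$ over $F_1$ and over $F_1(c)$ are both multiples of $2m$. They differ by at most one, so $c$ is algebraic over $F_1$. Hence $G$ is algebraic over $F_1$. By independence, its entries lie in $F_0$.

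By the case $n=2$, the field $F_0$ embeds in $\mathcal P$ with $u_1$ and $u_2$ sent to two distinct solutions. This again contradicts (∗). ∎
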